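# An absorbing phase for parity-preserving particle systems, and noncoexistence in the one-dimensional Neuhauser–Pacala model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every small finite-range perturbation of a one-dimensional voter model that treats the two types symmetrically and keeps the constant states absorbing clusters and has a tight interface. This settles the problem of noncoexistence and interface tightness for the Neuhauser–Pacala, affine and rebellious voter models near the voter point. We also prove that finite-range parity-preserving branching annihilating random walks on $\mathbb Z$ die out when the branching rate is small. The proof turns the "uniform coming down from infinity" argument of Berestycki, Garban and Sen into an induction on scales.

## 1. The problem and the results

Let $f_0,f_1$ be the frequencies of types 0 and 1 among the $2R$ nearest neighbours of a site of $\mathbb Z$, where $R\ge2$.

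- In the **Neuhauser–Pacala model** [NP], a 0 flips at rate $f_1(f_0+\alpha_0f_1)$ and a 1 at rate $f_0(f_1+\alpha_1f_0)$. The *neutral* case is $\alpha_0=\alpha_1=\alpha$.
- In the **affine voter model** [SS1], a 0 flips at rate $\alpha f_1+(1-\alpha)1_{f_1>0}$, and symmetrically for a 1.
- In the **rebellious voter model** [SS1], site $i$ flips at rate
$$\alpha(1_{x(i-1)\ne x(i)}+1_{x(i)\ne x(i+1)})+(1-\alpha)(1_{x(i-2)\ne x(i-1)}+1_{x(i+1)\ne x(i+2)}).$$

At $\alpha=1$ these are voter models. *Coexistence* means that some invariant law is not a mixture of the two constant states.

### Previous results

Coexistence holds for small $\alpha$ in the neutral Neuhauser–Pacala and rebellious models [NP, SS1]. In dimensions $d\ge2$, the Neuhauser–Pacala model also coexists for $\alpha<1$ close to 1 [CP, CMP]. In dimension one, Cardy and Täuber [CT] predicted the opposite behaviour: an absorbing phase in which the density of interfaces decays like $t^{-1/2}$.

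Noncoexistence or interface tightness has been proved for models with special structure. These include:

- voter models, possibly with exclusion dynamics added [CD, BFMP, SS2];
- the case $R=1$ and related double-branching walks [Su, NP, BK, BN];
- certain threshold voter models [ALM].

For the three models above, Swart [Sw] proved that strong interface tightness would imply noncoexistence. He wrote: "It is an open problem to prove either noncoexistence or interface tightness for any of these models for any $\alpha<1$." See also Question Q4 of [SS1]. I know of no later solution.

### Setting

A **rule** of range $r$ is a family of rates $c(w,w')\ge0$, indexed by words $w\ne w'$ in $\{0,1\}^{r+1}$. We require $c(w,w')=0$ unless $w$ is nonconstant and $w,w'$ have the same first letter and the same last letter. Each window of $r+1$ consecutive sites showing $w$ is rewritten as $w'$ at rate $c(w,w')$. Rules of range $r$ carry the Euclidean topology.

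Write $X_t$ for the process. Its **particles** are the points of
$$Y_t=\{i:X_t(i)\ne X_t(i+1)\}.$$

A rule is *type-symmetric* if its generator is invariant under exchanging 0 and 1. It is *symmetric* if it is type-symmetric or invariant under reflection of $\mathbb Z$. For type-symmetric rules $Y$ is Markov. Every translation-invariant, finite-range, parity-preserving system on subsets of $\mathbb Z$ without spontaneous births arises this way.

Let $p$ be a finitely supported rate function on $\mathbb Z\setminus\{0\}$ whose support generates the group $\mathbb Z$. The two **basic rules** are:

- the *voter rule*: site $i$ copies site $i+k$ at rate $p(k)$;
- the *annihilating rule*: particles jump by $k$ at rate $p(k)$ and annihilate when they land on the same site.

Put
$$\tau=\inf\{t\ge1:|Y_t|\le1\}.$$
For a finite initial state $y$, let $\gamma=1$ if $|y|$ is even and $\gamma=3$ if $|y|$ is odd.

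### New results

**Theorem 1.** Every basic rule of range $r$ has a neighbourhood in which each type-symmetric rule has the following properties.

(a) *Clustering.* For all initial states $y$, intervals $I$ and $t\ge1$,
$$E_y|Y_t\cap I|\le C(1+|I|/\sqrt t).$$
Moreover $\sup_{y,i}P_y(i\in Y_t)\to0$. In particular there is no coexistence.

(b) *Extinction.* For finite $y$, $P_y(\tau>t)\le t^{-\gamma/2+o(1)}$. In particular, even states die out. Equality holds if $|y|\ge2$ and every particle can always step to either neighbouring site at a positive rate.

(c) *Strong interface tightness.* The process started from one particle is positive recurrent modulo translations. Its equilibrium number of particles has finite mean.

(d) *Scaling limit.* There are $v\in\mathbb R$ and $\sigma>0$ with the following property. Start from the points $\lfloor \ell x_i\rfloor$, where $x_1<\dots<x_k$. As $\ell\to\infty$, the process $\ell^{-1}(Y_{\ell^2u}-v\ell^2u)$ converges to annihilating Brownian motions of variance $\sigma^2$, in finite-dimensional distributions for the Hausdorff topology.

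**Theorem 2.** A voter rule with symmetric $p$ has a neighbourhood in which no reflection-symmetric rule exhibits coexistence. Type symmetry is not required.

**Corollary.**

1. For $\alpha$ close to 1, the neutral Neuhauser–Pacala, affine and rebellious models satisfy (a)–(d).
2. The Neuhauser–Pacala model has no coexistence for $(\alpha_0,\alpha_1)$ in a full neighbourhood of $(1,1)$.
3. Add to an annihilating rule any translation-invariant finite-range branching mechanism with an even number of offspring. If the branching rate is small, every finite even state dies out.

Thus the neutral Neuhauser–Pacala and rebellious models each have two nontrivial phases. Part (b) confirms the exponent $3/2$ conjectured in [SV], for $\alpha$ near 1. The neighbourhoods are not explicit, and we do not prove that there is a single critical point.

### Method

Berestycki, Garban and Sen [BGS] obtain scaling limits of coalescing systems from two facts. First, finitely many particles converge. Second, the system comes down from infinity uniformly in bounded regions. Their argument needs no noncrossing property.

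We assume that a perturbed system comes down from infinity, and satisfies two companion estimates, up to time $\ell^2$. Their scheme then shows that on scale $\ell$ it is close to annihilating Brownian motions. The Brownian system satisfies strictly better estimates, so the assumptions extend to time $2\ell^2$.

The decisive point is that three Brownian motions avoid each other until time $t$ with probability of order $t^{-3/2}$, which is integrable. Improving an estimate by compactness is an idea from regularity theory, as in [AL]. We use no duality or monotonicity for the perturbed system.

## 2. Diffusive rules

We construct all processes from Poisson clocks. Give a particle the sign $+$ if it marks the pattern 01, and $-$ if it marks 10. A nonempty signed particle set determines the spins, so we use it as the state.

A **piece** of $y$ is a set of consecutive particles. It is itself a state. We use the following fact repeatedly.

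**Locality.** Split $y$ into finitely many pieces and run each separately, either with common clocks or independently. Up to and including the first time two of them are within distance $r$, their union evolves as the process started from $y$. This holds pathwise for common clocks, and in law for independent ones. Indeed, no window sees two pieces, and constant windows never change.

For finite $y$ put $d(y)=1+\operatorname{diam}y$, with $d(\emptyset)=1$. If $\max y$ is finite, the **advance** of the right end during $[0,t]$, in the frame of velocity $v$, is
$$\sup_{s\le t}(\max Y_s-\max y-vs).$$
The leftward advance of the left end is defined symmetrically.

Consider three conditions at a time $t\ge1$, with a constant $K$.

**(D)** $E_y|Y_t\cap I|\le K$ for every $y$ and every interval $I$ of length $\sqrt t$.

**(F)** There is a velocity $v_t$ such that, for every $y$, each finite end advances by more than $K\sqrt t$ during $[0,t]$ with probability at most $1/2$.

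**(R)** $P_y(\tau>t)\le K(d(y)/\sqrt t)^{1/2}$ for every finite $y$, and $P_y(\tau>t)\le Kt^{-5/4}$ if $|y|=1$.

A rule is **diffusive** if for some $K$ these hold at all $t\ge1$. Theorem 1 will follow from Proposition 3 below and the next result.

**Theorem 3.** The diffusive type-symmetric rules form an open subset of the type-symmetric rules of range $r$. Every symmetric diffusive rule satisfies (a)–(d).

**Lemma 1.** Suppose (F) holds on $[1,\bar t\,]$. For $1\le s\le\bar t$ we have $|v_s-v_{\bar t}|\le C/\sqrt s$. In the frame $v_{\bar t}$,
$$P_y(\text{a given end advances more than }\lambda\sqrt s\text{ during }[0,s])\le Ce^{-\kappa\lambda}.\tag{1}$$
The constants $C,\kappa>0$ depend only on $K$ and $r$.

*Proof.* Work first in the frame $v_s$, and restart each time the end has advanced another $K\sqrt s$. The overshoot is at most $r$. So the advance exceeds $k(K\sqrt s+r)$ with probability at most $2^{-k}$.

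Let $s\le s'\le\min(2s,\bar t)$, and start from one particle at 0. With positive probability, the nonempty set $Y_{s'}$ lies within $C\sqrt s$ of both $v_ss'$ and $v_{s'}s'$. Hence $|v_s-v_{s'}|\le C/\sqrt s$. Sum over dyadic scales and change frame. ∎

For a diffusive rule, $v_t$ therefore converges, and (1) holds for all $s\ge1$ in the limiting frame.

**Lemma 2.** Fix a parity, $0<\theta<\gamma$, $C_2\ge1$, and the constants in (1). There is $\varepsilon>0$ with the following property. Let $t\ge2$. Suppose that (1) holds for $1\le s\le t/2$, and that all finite $z$ of the given parity satisfy
$$P_z(\tau>t/2)\le C_2(d(z)/\sqrt t)^\gamma+\varepsilon.\tag{2}$$
Let $y$ have this parity and let $K\ge C_2+1$. If
$$P_y(\tau>s)\le K(d(y)/\sqrt s)^\theta\tag{3}$$
holds for $1\le s\le t/2$, then it holds for $s=t$.

*Proof.* Write $d=d(y)$. Take $M\ge2$, to be fixed below, and put $s=t/M^2$ and $\varepsilon=M^{-\theta}/2$. The claim is trivial if $d\ge\sqrt t$. It follows directly from (2) if $\sqrt s\le d<\sqrt t$.

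Suppose $d<\sqrt s$. Put $s_k=4^{-k}s$ for $0\le k\le k_*$, where $k_*$ is the last index with $s_k\ge d^2$. Put $s_{k_*+1}=0$. For every $k\le k_*$,
$$P_y(\tau>s_{k+1})\le K(d/\sqrt s)^\theta\,2^{\theta(k+1)}.$$

If $d(Y_s)>(1+4\lambda)\sqrt s$, then for some $k$ the diameter grows by more than $\lambda(k+1)\sqrt{s_k}$ during $[s_{k+1},s_k]$. By (1) and the Markov property,
$$P_y\big(\tau>s,\ d(Y_s)>(1+4\lambda)\sqrt s\big)\le CK(d/\sqrt s)^\theta\sum_{k\ge1}8^ke^{-\kappa\lambda k/2}.$$
Integrating over large $\lambda$, and using (3) for the remaining range, gives
$$E_y[(d(Y_s)/\sqrt s)^\gamma;\tau>s]\le CK(d/\sqrt s)^\theta,$$
where $C$ depends only on the constants in (1). Now apply (2) at time $s$:
$$P_y(\tau>t)\le K(d/\sqrt t)^\theta\big(CC_2M^{\theta-\gamma}+\varepsilon M^\theta\big).$$
Choose $M$ so that $CC_2M^{\theta-\gamma}\le1/2$. ∎

**Consequence.** Suppose (1) holds for all $s$, and (2) holds with an error $\varepsilon(t)\to0$. Then for each $\theta<\gamma$ there is $K$ such that (3) holds for all $s\ge1$ and all $y$ of that parity. Indeed, choose $K$ to cover bounded times and induct over dyadic time intervals.

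## 3. The basic rules are diffusive

Start coalescing walks with jump rates $p$ from all space-time points. Let $\xi_{s,t}$ be the set of positions at time $t$ of the walks started at time $s$.

Two walks at distance $x$ fail to meet by time $t$ with probability at most $Cx/\sqrt t$. This is the standard hitting estimate for a symmetric irreducible finite-range walk.

By translation invariance, the density of $\xi_{0,t}$ is the probability that 0 is the leftmost member of its coalescence class. In that event the walks from $-1$ and $0$ have not met. Hence
$$P(i\in\xi_{0,t})\le C/\sqrt t.\tag{4}$$

For $i\ne i'$, the events $\{i\in\xi_{0,t}\}$ and $\{i'\in\xi_{0,t}\}$ are negatively correlated [Ar, Lemma 1]. If both occur, two distinct points of $\xi_{0,t/2}$ travel to $i,i'$ without meeting. Sum over those two points, apply negative correlation at time $t/2$, and reverse the two walks. This gives
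$$P(i,i'\in\xi_{0,t})\le\frac Ct\cdot\frac{|i-i'|}{\sqrt t}.\tag{5}$$

Next, in the frame of the mean drift, we claim that for $\lambda,t\ge1$,
$$P\big(\text{some walk from }(-\infty,0]\times[0,t]\text{ exceeds }C\lambda\sqrt t\text{ by time }t\big)\le Ce^{-\lambda}.\tag{6}$$

We use chaining; compare [BMSV]. Put $h_k=2^{-k}t$ and choose $k_*$ with $1\le h_{k_*}<2$. Put $w_k=\lambda(k+1)\sqrt{h_k}$. Define levels by $b_{k_*}=w_{k_*}$ and $b_{k-1}=b_k+w_k$, so that $b_{-1}\le C\lambda\sqrt t$.

For a walk started at time $s$, let $s_k$ be the multiple of $h_k$ in $[s+h_k,s+2h_k)$. At time $s_k$ the walk lies in $\xi_{s_k-h_k,s_k}$. If it exceeds $b_{-1}$ by time $t$, one of two things happens.

- It exceeds $b_{k_*}$ within time 4 of its start. From a given site, the expected number of chains of $n$ jump arrows in a time interval of length 5 is at most $C^n/n!$. So the probability that some walk does this is at most $Cte^{-w_{k_*}}$.
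- For some $0\le k\le k_*$, it is at most $b_k$ at time $s_k$ and exceeds $b_k+w_k$ within a further time $3h_k$. There are at most $2^k+2$ possible values of $s_k$. By (4) and the exponential maximal inequality, each contributes at most
$$Ch_k^{-1/2}\sum_{x\ge0}e^{-(w_k+x)/\sqrt{h_k}}\le Ce^{-\lambda(k+1)}.$$

Summing proves (6). Its mirror image holds as well.

**Proposition 3.** The basic rules are diffusive.

*Proof.* Annihilating walks form a subset of the coalescing walks with the same starting points. So (4) gives (D), and (6) gives (F). A union bound over adjacent starting sites gives $P_y(\tau>t)\le Cd(y)/\sqrt t$. From one particle, $\tau=1$. This proves (R).

In the voter rule, ancestral lines are coalescing walks. A particle at $(i,t)$ requires the lines from $i$ and $i+1$ not to have met, which gives (D). If $\max y=0$, a particle at $(i,s)$ requires one of these two lines to end in $(-\infty,0]$. So (6), in reversed time, gives (F).

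For (R), let $\min y=0$ and $\max y=d-1$. Let $\Xi$ be the set of sites in $[1,d-1]$ that have descendants at time $t/4$.

If $y$ is even and $\Xi=\emptyset$, then $Y_{t/4}=\emptyset$. By (4), $P(\Xi\neq\emptyset)\le Cd/\sqrt t$.

If $y$ is odd and $|\Xi|\le1$, then from time $t/4$ onward $Y$ coincides with one of the two processes started from a single particle at $0$ or at $d-1$. By (5), $P(|\Xi|\ge2)\le C(d/\sqrt t)^3$.

The single-particle process is positive recurrent modulo translations. This is [SS2, Theorem 1], which requires a finite second moment and an irreducible symmetrized kernel. So each of these two processes is a singleton at some time in $[t/4,t/2]$, with probability tending to 1.

Thus (2) holds with $\varepsilon(t)\to0$. The consequence of Lemma 2, with $\theta=1/2$ for both parities and $\theta=5/2$ for odd states, gives (R). ∎

## 4. The Brownian limit

Fix a symmetric diffusive rule $c^*$, with limiting velocity $v^*$. Call $(c_j,\ell_j)$ **admissible** if:

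- $c_j\to c^*$ and $\ell_j\to\infty$;
- $c_j$ satisfies (D), (F) and (R) on $[1,\ell_j^2]$, with $K$ independent of $j$.

The constant sequence $c_j=c^*$ is admissible for any $\ell_j\to\infty$.

Fix an admissible sequence. We write $\ell=\ell_j$ and pass to subsequences freely. Constants do not depend on $j$, and $o(1)$ refers to $j\to\infty$.

*Rescaled units* are given by
$$(i,s)\mapsto\big((i-v_js)/\ell,\ s/\ell^2\big),$$
with $v_j$ chosen in the next lemma. The quantity $d(y)$ is always measured in lattice units. A **wall** is a finite odd piece with $d(y)\le\ell^{9/10}$.

### One wall

**Lemma 4.** There are $\sigma>0$, depending only on $c^*$, velocities $v_j$, and $\beta\in\mathbb R$, such that the following hold along a subsequence.

1. Estimate (1) holds in the frame $v_j$ for $1\le s\le\ell^2$.
2. Start from one particle of sign $\pm$ at 0. In rescaled units, both ends converge in law, locally uniformly, to the same path $\sigma B_u\pm\beta u$.
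3. On each bounded rescaled time interval, this process is always a wall with probability tending to 1. Its longest period without being a singleton tends to 0 in probability.
4. If the $c_j$ are type-symmetric, then $\beta=0$. If $c_j=c^*$, then $\beta=0$ and we may take $v_j=v^*$. If the $c_j$ are reflection-symmetric, then $v_j=0$.

*Proof.* We use lattice units. Restarting at $\tau$ cuts the process into i.i.d. cycles, with duration $\tau\ge1$ and displacement $\Delta$.

Let $v^0$ be the velocity that Lemma 1 provides for $\bar t=\ell^2$. Let $\rho$ be the largest distance of a particle from the starting point during a cycle, in that frame. Apply (R) and (1) at time $\min(x^{19/10},\ell^2)$. For $x\ge1$ this gives
$$P(\rho>x,\ \tau\le\ell^2)\le Kx^{-19/8}+Ce^{-\kappa x^{1/20}}.\tag{7}$$
Hence $\tau1_{\tau\le\ell^2}$ and $\rho^21_{\tau\le\ell^2}$ are uniformly integrable.

For $c^*$ the same bounds hold without truncation. The law of large numbers and (1) give $v^*=E^*\Delta/E^*\tau$ for both signs. Define
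$$\sigma^2=E^*(\Delta-v^*\tau)^2/E^*\tau.$$
By symmetry, this does not depend on the sign.

For $c_j$ and the two signs, define
$$v_j^\pm=E[\Delta;\tau\le\ell^2]\big/E[\tau;\tau\le\ell^2].$$
We claim that $|v_j^\pm-v^0|\le C/\ell$.

Put $\zeta=(\Delta-v^0\tau)1_{\tau\le\ell^2}$, and consider $n=\lfloor\eta\ell^2\rfloor$ cycles with $\eta$ small and fixed. For large $C$, each of the following events has probability at least $5/6$:

- the cycles end before time $\ell^2$, by Markov's inequality applied to $\tau\wedge\ell^2$;
- all particles stay within $C\ell$ of the origin of the frame until time $\ell^2$, by (1);
- the sum of the $n$ copies of $\zeta$ is within $C\ell$ of $nE\zeta$, by Chebyshev's inequality.

The three events intersect, so $|E\zeta|\le C/\ell$. This proves the claim.

Put $v_j=(v_j^++v_j^-)/2$, and pass to a subsequence on which $\ell(v_j^+-v_j^-)/2\to\beta$. By the claim, (1) and (7) hold in the frames $v_j$ and $v_j^\pm$.

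Coupling the clocks shows that the law of $(\tau,\Delta)$ converges in total variation to its law under $c^*$. The variables $(\Delta-v_j^\pm\tau)1_{\tau\le\ell^2}$ are centred and have uniformly integrable squares. It follows that $v_j^\pm\to v^*$ and that their variances converge to $\sigma^2E^*\tau$.

At most $T\ell^2+1$ cycles begin by time $T\ell^2$. Fix $\varepsilon>0$. By (R) and (7), with probability tending to 1, none of them has $\tau>\varepsilon\ell^2$ or $\rho>\ell^{9/10}/3$. Here we use $\frac9{10}\cdot\frac{19}8>2$. This proves 3. The functional central limit theorem for triangular arrays, and the law of large numbers for the durations, now give 2.

Type symmetry gives $v_j^+=v_j^-$, and reflection symmetry gives $v_j^+=-v_j^-$. If $c_j=c^*$, then Cauchy–Schwarz gives
$$|v_j^\pm-v^*|\le CP(\tau>\ell^2)^{1/2}=o(1/\ell).$$
This proves 4.

Finally, suppose $\sigma=0$. Under $c^*$, start two particles at distance $\lfloor\ell\rfloor$. By 2 and locality, $P(\tau>T\ell^2)\to1$ for every $T$. This contradicts (R). ∎

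**Lemma 5.** There is $m<\infty$, depending only on $c^*$, such that for each fixed $\delta\in(0,1]$,
$$E_y|Y_{\delta\ell^2}|\le m+o(1)$$
uniformly over walls $y$. Under $c^*$, started from one particle, $\sup_sE|Y_s|\le m$.

*Proof.* Let $2\le s\le\ell^2$ and $d(y)\le\sqrt s$. Take an interval $J$ of length $C\sqrt s\log s$ centred on $y$ in the moving frame. By (1), the expected number of particles outside $J$ at time $s$ is at most $Cs^{-2}$. Applying (D) over $[s/2,s]$ inside $J$ gives
$$E_y[|Y_s|;\tau>s]\le C(\log s)P_y(\tau>s/2)+Cs^{-2}.\tag{8}$$

Let $g_j(s)$ be the left side when $y$ is one particle, and let $g^*$ be its analogue for $c^*$. By (R), $g_j(s)\le C(1+s)^{-9/8}$ for $s\le\ell^2$. The function $g^*$ obeys this bound for all $s$. Also $g_j\to g^*$ locally uniformly, by coupling the clocks and bounding the growth of the diameter by a Poisson process.

Set $m=\sum_{k\ge0}\sup_{[k,k+1]}g^*$. Decompose according to the start of the current cycle. These starting times are at least 1 apart, so from one particle,
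$$\sup_{s\le\ell^2}E|Y_s|\le\sum_{0\le k\le\ell^2}\ \sup_{[k,k+1]\cap[0,\ell^2]}g_j\longrightarrow m.$$
The same decomposition proves the assertion about $c^*$.

For a wall and $s=\delta\ell^2$, (R) shows that (8) is $O(\ell^{-1/20}\log\ell)$. On $\{\tau\le s\}$, use the strong Markov property at $\tau$. ∎

### Finitely many pieces

For the rest of this section we use rescaled units and fix a horizon $T$.

**Proposition 6.** Suppose $y_j$ consists of $k$ finite pieces that shrink to distinct points $x_1<\dots<x_k$. Suppose the parity of each piece, and the sign of its first particle, do not depend on $j$.

Let $A$ be annihilating Brownian motions started from the $x_i$ that carry odd pieces, with variance $\sigma^2$ and drift $\pm\beta$ according to sign. There is a coupling under which the following hold, with probability tending to 1 and with errors tending to 0 in probability.

(i) Up to time $T$, every space-time point of $Y$ is within $o(1)$ of the graph of $A$ or of a point $(x_i,0)$.

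(ii) Given $u_j\to u\in(0,T]$, the set $Y_{u_j}$ consists of $|A_u|$ walls, one within $o(1)$ of each point of $A_u$.

(iii) After truncation at $T$, both $\tau$ and $\inf\{u:|Y_u|\le1\}$ converge to $\inf\{u:|A_u|\le1\}$.

*Proof.* By (R) and (1), a piece of diameter $o(1)$, run on its own, reaches its time $\tau$ within time $o(1)$ and distance $o(1)$. An even piece has then vanished. An odd piece has become one particle, and Lemma 4 applies to it.

Run all the initial pieces independently, and call the odd ones $Z^i$. By Skorokhod's representation theorem, we may assume that their ends converge uniformly on $[0,T+1]$ to independent Brownian paths $B^i$.

Initially every $Z^i$ is *active*. When two active processes first come within $r$ lattice units, deactivate both. Replace them by a fresh process started from their union.

Call the active processes, the replacement processes and the even initial pieces the *components*. By locality, their union has the law of $Y$ until a *failure*. A failure is either two simultaneous contacts, or an even component coming within $r$ lattice units of another component. After a failure, continue with any process of the correct law.

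The first contact time of $Z^i$ and $Z^{i'}$ converges to the first meeting time of $B^i$ and $B^{i'}$, because Brownian paths cross immediately after meeting. Almost surely these finitely many meeting times are distinct and differ from $0$, $u$ and $T$. Almost surely no third path is present at any of these meetings. So for large $j$, the deactivations follow the annihilations of $A$.

Each replacement starts from an even piece of diameter $o(1)$, so it vanishes within time and distance $o(1)$. Hence the probability of a failure tends to 0. Assertions (i)–(iii) now follow from Lemma 4. ∎

Any sequence of states with boundedly many particles in a bounded interval has a subsequence of this form. Thus bounds deduced from Proposition 6 that are uniform in $A_0$ hold uniformly over such states, up to $o(1)$.

### Arbitrary initial states

Condition (D) leaves boundedly many particles in a bounded window. We must also show that the outside cannot influence the middle of the window. This needs proof, since on the diffusive scale the a priori speed of propagation is infinite.

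**Proposition 7.** Fix $\delta\in(0,1]$ and $\varepsilon>0$. Let $Y'$ start at time $\delta$ from $Y_\delta\cap[-N,N]$ and use the same clocks as $Y$. For all large $N$, all $j\ge j_0(N)$ and every initial state, with probability at least $1-\varepsilon$:

- $|Y'_\delta|\le N^{9/8}$;
- $Y$ and $Y'$ agree on $[-N/2,N/2]$ throughout $[\delta,T]$.

*Proof.* By (D), the first assertion fails with probability at most $C\delta^{-1/2}N^{-1/8}$. Condition on a value of $Y_\delta$ for which it holds, and reset time to 0. We build two staircases of empty space-time boxes that shield the middle.

Put $h=T/N$ and $a=N^{-1/4}$. Define slots
$$J_q=[-N+2a(q-1),\,-N+2aq],\qquad q\ge1.$$
Set $q_{-1}=0$. For $0\le k<N$, let $q_k$ be the least $q>q_{k-1}$ with $Y'_{kh}\cap J_q=\emptyset$. Choose slots in the same way starting from $N$ and moving left.

*Step 1: the chosen slots stay outside $(-N/2,N/2)$.* By Proposition 6, we may suppose that at each time $kh$, every particle of $Y'$ is within $a/2$ of one of at most $N^{9/8}$ Brownian paths. To cover time 0, we include a path from each even initial piece.

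Outside an event of probability at most $CN^3e^{-\kappa\sqrt N}$, no path moves more than $a$ between consecutive grid times.

Charge each skipped slot to a path that is within $a/2$ of it when it is skipped. Suppose slots $q<q'$, skipped at steps $k\le k'$, are charged to the same path. There are $k'-k$ chosen slots between them, so $k'-k\le q'-q-1$. Comparing the lower and upper bounds on the displacement of the path gives
$$2a(q'-q-1)-a\le a(k'-k)\le a(q'-q-1).$$
Hence $q'-q\le2$, and each path is charged at most three times.

The slots used or skipped therefore have total length at most
$$2a(N+3N^{9/8})\le8N^{7/8}\le N/2$$
for large $N$. The same holds on the right.

*Step 2: no influence crosses the chosen slots.* Suppose that at time $kh$ the two chosen slots lie on their respective sides of $(-N/2,N/2)$. Suppose also that $Y$ and $Y'$ agree on these slots and between them.

The slots are then empty in both processes. They split each process into three pieces, and the middle piece is common to both. At most six distinct ends face the slots.

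By (1), conditionally on the past, none of these ends advances more than $a/2$ in time $h$, except with probability
$$Ce^{-\kappa a/(2\sqrt h)}\le Ce^{-\kappa' N^{1/4}}.$$
By locality, $Y$ and $Y'$ then agree between the midpoints of the two slots throughout $[kh,(k+1)h]$. The next slots lie between these midpoints, so we can induct.

The total error from the two steps is at most $CN^3e^{-\kappa\sqrt N}+CNe^{-\kappa' N^{1/4}}+o(1)$. ∎

**Corollary 8.** Consider states $y\subset(-\infty,0]$ whose rightmost particle has a given sign, and let $b=\pm\beta$ be the corresponding drift. For $x>2$ and $L>0$, uniformly over these states,
$$P_y\Big(\sup_{u\le T}\max Y_u>x\Big)\le P\Big(\sup_{u\le T}(\sigma B_u+bu)\ge x-2\Big)+o(1),$$
$$P_y(\max Y_T>-L)\le P(\sigma B_T+bT\ge-L-2)+o(1).$$
The mirror statements hold for left ends.

*Proof.* By (1), for small $\delta$ the right end stays below 1 until time $\delta$, with probability at least $1-\varepsilon$. Apply Propositions 7 and 6 with $N/2>\max(x+1,L)$.

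The rightmost particle of $A$ moves as a Brownian motion with drift $b$, except that it jumps left at annihilations. When $Y$ first exceeds $x$, it has a particle in $[x,x+1]$, where it agrees with $Y'$. This gives the first bound.

For the second bound, the first one shows that $Y$ is unlikely to reach $N/2-1$ when $N$ is large. Off that event, compare $Y_T$ with $A_{T-\delta}$. Finally let $\delta,\varepsilon\to0$. ∎

## 5. The estimates reproduce themselves

When $\beta=0$, the system $A$ is a subset of a system of coalescing Brownian motions. We use three results of [MRTZ] for unit variance: Lemmas 1 and 2 there, and the upper bound in their main theorem.

- From any initial set, the one-point density at time $u$ is at most $(\pi u)^{-1/2}$.
- For $|x|,|x'|\le L\sqrt u$, the two-point density is at most $C_L|x-x'|u^{-3/2}$.
- Let $G_u$ be the Gaussian kernel and $V(x)=\prod_{i<i'}|x_i-x_{i'}|$. Divide the transition density from $x$ to $z$ of $k$ ordered Brownian motions, killed on meeting, by $V(x/\sqrt u)V(z/\sqrt u)$. The result lies between positive constant multiples of $\prod_iG_u(x_i,z_{k+1-i})$ and $\prod_iG_u(x_i,z_i)$.

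These give the following bounds, uniformly over finite $A_0$, with constants depending only on $\sigma$.

**(B1)** $E|A_u\cap I|\le|I|/(\sigma\sqrt{\pi u})$.

**(B2)** For $u\in[1/4,2]$, two points of $A_u\cap[-5,5]$ lie within distance $\eta$ of each other with probability at most $C\eta^2$.

**(B3)** If $A_0$ has diameter at most $x$, then $P(|A_u|\ge2)\le C(x/\sqrt u)^\gamma$, where $\gamma$ is given by the parity of $A_0$.

**(B4)** Let $A_0$ have two or three points, with gaps in $[1,2]$, and let $M\ge2$. With probability at least $\kappa_0M^{-\gamma}$, all points survive to time $M^2$ and then have gaps in $(M,2M)$.

To check (B3) in the odd case, let the starting points be $x_1<\dots<x_n$. If at least three coalescing paths remain distinct, then for some $i$ the paths from $x_i,x_{i+1},x_n$ have not met. For $x\le\sqrt u$ this has probability at most $C(x_{i+1}-x_i)x^2u^{-3/2}$. Sum over $i$. In the even case, use the two extreme paths.

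**Lemma 9.** Suppose $\beta=0$. There is $C_2$, depending only on $\sigma$, such that (2) holds with $\varepsilon=o(1)$, uniformly over finite $z$ and lattice times $t\in[\ell^2,2\ell^2]$.

*Proof.* Taking $C_2\ge2^{3/2}$, we need only consider sequences with $d(z_j)/\ell\to x\le1$. Use rescaled units and fix $\eta>0$.

By (1), there is $\delta<1/4$ such that $Y_\delta$ lies in a deterministic interval of length $x+\eta$, with probability at least $1-\eta$. By (D), the number of particles in this interval is tight. Proposition 6(iii) and (B3) give
$$\limsup_jP_{z_j}(\tau>1/2)\le C(x+\eta)^\gamma+\eta,$$
where $C$ depends only on $\sigma$. Let $\eta\to0$. ∎

**Lemma 10.** Suppose $\beta=0$. In rescaled units, uniformly in $y$ and $t\in[1,2]$,
$$E_y|Y_t\cap[-2,2]|\le10m/\sigma+o(1).$$

*Proof.* Convergence in law does not by itself bound this expectation. We therefore use the Brownian limit at time $t-\delta$, and estimate the remaining time directly. Fix a small $\delta$, and put $a=\delta^{2/5}$ and $Q=|Y_t\cap[-2,2]|$. The constants below do not depend on $\delta$.

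Let $G$ be the event that $Y_{t-\delta}$ splits into consecutive pieces $y_0,\dots,y_{\nu+1}$ such that:

- $y_0\subset(-\infty,-3]$ and $y_{\nu+1}\subset[3,\infty)$, either possibly empty;
- $y_1,\dots,y_\nu$ are walls contained in $[-5,5]$;
- distinct pieces are at distance at least $3a$.

Take $\nu$ minimal. On $G$ we have $\nu\le5/a$.

Apply Proposition 7 from time $1/2$, and then Proposition 6(ii) with $u=t-\delta-1/2$. Suppose the points of $A_u\cap[-5,5]$ are $4a$-separated. Then the walls attached to $A_u\cap[-4,4]$ give a splitting as above. The error in Proposition 7 is arbitrarily small, and $\nu$ is bounded on $G$. So (B1) and (B2) yield
$$P(G^c)\le C\delta^{4/5}+o(1),\qquad E[\nu;G]\le10/\sigma+o(1).\tag{9}$$
By (D) over the last $\delta$ units of time,
$$E[Q;G^c]\le C\delta^{-1/2}P(G^c)\le C\delta^{3/10}+o(1).\tag{10}$$

Now condition on a state in $G$, reset time to 0, and run its pieces with the clocks of $Y$. Let $H$ be the event that one of the at most $2\nu+2$ inner ends advances more than $a$ by time $\delta$. Off $H$, locality shows that $Q$ is at most the total number of particles in the processes started from $y_1,\dots,y_\nu$. By Lemma 5,
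$$E[Q;H^c]\le\nu(m+o(1)).\tag{11}$$

To treat $H$, choose $k_*$ with $1\le\ell^2\delta2^{-k_*}<2$. Put $s_k=\delta(1-2^{-k})$ for $k\le k_*$, and $s_{k_*+1}=\delta$. Let $H_k$ be the event that one of these ends advances more than $a2^{-k/4}/7$ during $[s_k,s_{k+1}]$. Since $\sum_k2^{-k/4}<7$, we have $H\subset\bigcup_kH_k$. By (1),
$$P(H_k)\le C(\nu+1)\exp(-\kappa2^{k/4}\delta^{-1/10}).$$

Given the past at time $s_{k+1}$, the expectation of $Q$ is at most $C2^{k/2}\delta^{-1/2}$. For $k<k_*$ this is (D). For $k=k_*$ it is the trivial bound $Q\le C\ell$. Summing over $k$,
$$E[Q;H]\le C\delta^{-1}\exp(-\kappa\delta^{-1/10}).\tag{12}$$

Combine (9)–(12), let $j\to\infty$, and then let $\delta\to0$. ∎

The constants $\sigma$, $m$ and $C_2$ depend on $c^*$ but not on $K$. This is what allows the induction to close.

**Proposition 11.** Let $c^*$ be symmetric and diffusive, and let $c_j\to c^*$ be rules that are not diffusive. Then, along a subsequence, there are $\ell_j$ such that $(c_j,\ell_j)$ is admissible with $\beta\ne0$.

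*Proof.* Choose
$$K>\max(2+3\sigma,\ 10m/\sigma,\ C_2+1).$$
Take $K$ so large that, at all times, $c^*$ satisfies (D) and (R) with constant $K/2$, and satisfies (F) in the frame $v^*$ with $1/4$ in place of $1/2$.

Let $t_j$ be the infimum of the times at which $c_j$ violates one of the three conditions with constant $K$. It is finite because $c_j$ is not diffusive.

We claim that $t_j\to\infty$. Fix $\bar t$ and couple the clocks of $c_j$ and $c^*$. Since the range is finite, the two processes agree on any given bounded space-time box with probability tending to 1, uniformly in the initial state. This transfers (D) on $[1,\bar t\,]$ to $c_j$. It also transfers (F), since the first crossing of the relevant level occurs in a bounded box. Condition (R) is trivial when $d(y)\ge\sqrt{\bar t}$. Only finitely many states remain up to translation, and the coupling handles these. This proves the claim.

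Put $\ell_j^2=2t_j/3$. The sequence is admissible. Suppose that $\beta=0$ along the subsequence given by Lemma 4. For large $j$ and all $t\in[\ell^2,2\ell^2]$:

- (D) holds by Lemma 10.
- (F) holds by Corollary 8, since $P(\sigma\sup_{u\le2}B_u\ge K-2)\le2/9$.
- (R) holds by Lemmas 9 and 2, with $\theta=1/2$ for general $y$ and $\theta=5/2$ for singletons.

Thus the three conditions hold up to time $4t_j/3$. This contradicts the definition of $t_j$. ∎

## 6. Proofs of the theorems

### Proof of Theorems 3 and 1

Openness follows from Proposition 11, because type-symmetric sequences have $\beta=0$.

Now let $c^*$ be any symmetric diffusive rule. We apply Sections 4 and 5 to the constant sequence, for which $\beta=0$.

(a) The first bound is (D). For the second, take $\ell=\sqrt t$ and translate so that $(i,t)$ rescales to $(o(1),1)$. Apply Proposition 7 from time $1/2$, then Proposition 6 and (B1). For every $\eta>0$ they give $P_y(i\in Y_t)\le C\eta+o(1)$, uniformly in $y$ and $i$. Hence every invariant law is carried by states without particles.

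(b) Lemma 9 and the consequence of Lemma 2 give (3) for every $\theta<\gamma$. This is the upper bound.

For the lower bound, let $k\in\{2,3\}$ have the parity of $|y|$. Call a state *$\ell$-spread* if it consists of $k$ walls at scale $\ell$, with gaps in $[\ell,2\ell]$.

Fix $M\ge2$ and start from an $\ell$-spread state, with $\ell\ge\ell_0(M)$. By Proposition 6 and (B4), with probability at least $\kappa_0M^{-\gamma}/2$ the process keeps at least two particles until time $M^2\ell^2$ and is then $M\ell$-spread.

Nearest-neighbour steps lead from $y$ to an $\ell_0$-spread state without the number of particles dropping below two. Iterating,
$$P_y(\tau>M^{2n}\ell_0^2)\ge\kappa_{y,M}(\kappa_0M^{-\gamma}/2)^n.$$
Since $\kappa_0$ does not depend on $M$, letting $M\to\infty$ gives the exponent $\gamma/2$.

(c) By (b), $E_y\tau<\infty$ for each of the finitely many states reachable in one jump from a singleton. This gives positive recurrence. Lemma 5 and Fatou's lemma bound the equilibrium mean by $m$.

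(d) This is Proposition 6(ii), with $v=v^*$.

Theorem 3 is proved. Together with Proposition 3, it gives Theorem 1. ∎

### Proof of Theorem 2

Suppose that reflection-symmetric rules $c_j$, each exhibiting coexistence, converge to the voter rule $c^*$. By Theorem 3, none of them is diffusive. Proposition 11 gives an admissible subsequence with $\beta\ne0$, and $v_j=0$ by Lemma 4. After exchanging the names of the types if necessary, the pattern 01 has drift $-|\beta|$. We show that type 1 takes over.

Choose $x>2$ with
$$P\Big(\sup_{u\ge0}(\sigma B_u-|\beta|u)\ge x-2\Big)<\tfrac12.$$
Put $L=4x+6$, and choose $T$ with $P(\sigma B_T-|\beta|T\ge-L-2)<1/2$.

Fix a large $j$ and use rescaled units. Consider any state $y\subset(-\infty,0]$ with type 1 to its right. Let $W=\max(0,\sup_{u\le T}\max Y_u)$. By Corollary 8,
$$P(W>x)\le\tfrac12,\qquad P(\max Y_T\le-L)\ge\tfrac12.$$
Restarting as in Lemma 1 gives $P(W>k(x+1))\le2^{-k}$. Therefore
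$$E\max(\max Y_T,-L)\le2(x+1)-L/2=-1.$$

Define $F_0=0$ and $F_{k+1}=\max(\max Y_{(k+1)T},F_k-L)$. The increments of $F$ have conditional mean at most $-1$ and uniformly exponential tails. The excess of $\max Y$ over $F_k$ during $[kT,(k+1)T]$ also has a uniformly exponential tail. Hence $\max Y_u\to-\infty$ almost surely, and the upper tail of $\sup_u\max Y_u$ tends to 0 uniformly in $y$. The mirror statement holds by reflection symmetry.

By locality, a sufficiently long block of 1s therefore expands to cover $\mathbb Z$ with probability at least $1/2$, whatever the spins outside it. Every voter move has positive rate under $c_j$. So from any state containing a 1, such a block forms with positive probability.

Subtract from a coexisting invariant law its atoms at the two constant states, and normalize. This gives an invariant law $\mu$ with no mass on the constant states. Under $\mu$, the process converges pointwise to the all-1 state with some probability $q>0$. By invariance,
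$$\mu(X\equiv1\text{ on }[-n,n])\ge q\quad\text{for every }n.$$
So $\mu$ gives the all-1 state mass at least $q$, a contradiction. ∎

The Corollary follows because each family listed there has bounded range and depends continuously on its parameters. Each reduces to a basic rule at $\alpha=1$, at $(\alpha_0,\alpha_1)=(1,1)$, or at branching rate zero.
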